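\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathsf D}
\newcommand{\tO}{\widetilde O}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Diffusive behaviour through resonances and islands of stability for the generalized Arnold example}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kaloshin, Zhang and Zhang showed that in the generalized Arnold example the action of the rotor converges to an It\^o diffusion, for a suitable singular measure of initial conditions. Their theorem concerns an open set of trigonometric perturbations and stops before the first resonance. We prove a diffusion limit for generic smooth perturbations, and for almost every trigonometric one. It holds on the whole line, resonances included, and for entire paths. Resonances are handled by a forward--backward martingale estimate that uses preservation of area in place of a resonant normal form. We also disprove their conjecture that such a limit holds for Lebesgue measure: for an open and dense set of potentials, along a sequence $\eps\to0$, a fixed fraction of the initial conditions never diffuses.
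\end{abstract}

\tableofcontents

\section{The main results}

The generalized Arnold example is a rotor and a pendulum joined by a small periodic coupling:
\begin{equation}\label{H}
H_\eps=\frac{I^2}2+\frac{p^2}2+\cos q-1+\eps H_1(p,q,I,\ph,t).
\end{equation}
Here $p,I\in\R$, $q,\ph,t\in\T=\R/2\pi\Z$ and $H_1\in C^\infty$. We call $H_1$ a \emph{potential} if it depends only on $(q,\ph,t)$. Arnold \cite{Arn} took $H_1=(\cos q-1)(\cos\ph+\cos t)$. For generic $H_1$ there are individual orbits along which $I$ changes by order one and crosses resonances, see e.g.\ \cite{T2}. Chirikov \cite{Ch} predicted that an ensemble of orbits near the separatrices spreads diffusively.

Put $L=\log(1/\eps)$ and
\[
D^\nu_\eps(I^*)=\{p^2+q^2\le\nu^2\eps,\ |I-I^*|\le\eps,\ (\ph,t)\in\T^2\},\qquad D_\eps=D^1_\eps .
\]
Let $\mathcal I^\eps(s)$ be the action of an orbit after time $s\eps^{-2}L$. A probability measure on initial conditions turns $\mathcal I^\eps$ into a random process. We compare it with a diffusion
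\begin{equation}\label{SDE}
dX_s=b(X_s)\,ds+\sigma(X_s)\,dB_s,\qquad X_0=I^* .
\end{equation}

\subsection{The diffusion conjecture and earlier work}

Kaloshin, Zhang and Zhang formalized Chirikov's prediction as follows.

\begin{conj}[{\cite[Conjecture 1.1]{KZZ}}]\label{conj}
For generic $H_1$ there are smooth $b$ and $\sigma>0$ such that, for initial conditions uniformly distributed in $D_\eps(I^*)$ and every $s>0$, the law of $\mathcal I^\eps(s)$ tends to that of $X_s$ as $\eps\to0$.
\end{conj}

Their main theorem gives this convergence for a Bernoulli measure on a normally hyperbolic lamination. It requires $H_1$ to be a trigonometric polynomial close to one that is independent of $\ph$, and the process is stopped at a fixed distance from the resonances. They list three extensions as open: to the whole line, to generic trigonometric perturbations, and to generic smooth or analytic perturbations.

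The probabilistic input of \cite{KZZ} is a limit theorem for random cylinder maps with trigonometric first order terms \cite{CK,CGK}. The proof in \cite{CGK} covers the non-resonant domain, and refers to a companion paper for a Freidlin--Wentzell analysis of the finitely many resonances. As noted in \cite{KZZ}, the model of \cite{CK} does not cover the resonances of \eqref{H}.

Two later results concern a priori chaotic systems, in which the splitting of separatrices does not vanish with $\eps$. Capi\'nski and Gidea \cite{CG} select initial conditions that realize any prescribed constant drift and variance. Guardia, Kaloshin, Mart\'in and Rold\'an \cite{GKMR} obtain a diffusion limit for Bernoulli measures in the restricted three-body problem, under numerically verified hypotheses.

We obtain the three extensions, and we disprove Conjecture \ref{conj}.

\subsection{Melnikov potentials and random choice of loops}

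Let $\gamma^\pm(s)=\pm(2/\cosh s,\,4\arctan e^s)$ be the separatrices in the $(p,q)$-cylinder. The Melnikov potentials are
\begin{equation}\label{Mel}
M^\pm(I,\ph,t)=\int_\R\big[H_1(\gamma^\pm(s),I,\ph+Is,t+s)-H_1(0,0,I,\ph+Is,t+s)\big]ds .
\end{equation}
Write $z=(I,\ph)\in\A=\R\times\T$, $\D=I\partial_\ph+\partial_t$, and $\av{\cdot}$ for the mean over $\ph$. Put
\[
m^\pm(z,\tau)=M^\pm(I,\ph+I\tau,\tau).
\]
A nondegenerate critical point $\tau\in\R$ of $m^\pm(z,\cdot)$ gives a homoclinic loop that changes $I$ by about $-\eps\partial_\ph m^\pm(z,\tau)$. We call $\partial_\ph m^\pm(z,\tau)$ its \emph{slope}. Let $v_{\min}(z)$ and $v_{\max}(z)$ be the infimum and supremum of all these slopes, for both signs. Our hypothesis at an action $I$ is:
\begin{itemize}
\item[{\bf[M]}] $v_{\min}(I,\ph)<v_{\max}(I,\ph)$ for all $\ph$, and $\av{v_{\min}}<0<\av{v_{\max}}$.
\end{itemize}

The critical points need not form graphs over all of $\A$, so we work with local ones. A \emph{branch} $j$ consists of a sign $\varsigma_j$, an open set $U_j\subset\A$ and a smooth family $\tau_j(z)$, $z\in U_j$, of nondegenerate critical points of $m^{\varsigma_j}(z,\cdot)$. Put $m_j(z)=m^{\varsigma_j}(z,\tau_j(z))$.

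A \emph{rule} is a family of branches together with a smooth locally finite partition of unity $(\rho_j)$ on $\A$, with $\operatorname{supp}\rho_j\subset U_j$, such that:
\begin{itemize}
\item[{\bf[R1]}] $\sum\rho_j\,dm_j=d\bar m$ for a function $\bar m:\A\to\R$;
\item[{\bf[R2]}] $a:=\sum\rho_jv_j^2>0$ everywhere, where $v_j=-\partial_\ph(m_j-\bar m)$.
\end{itemize}
The rule is \emph{Bernoulli} if every $U_j=\A$ and the $\rho_j$ are constant. Then [R1] is automatic.

A rule does not depend on $\eps$. It defines measures $\mu^\eps$ on initial conditions (Section \ref{s:measure}). Under $\mu^\eps$ the orbit makes one loop in each time interval of length about $10L$, and at the position $z$ it takes the loop $j$ with probability $\rho_j(z)$. For a Bernoulli rule, $\mu^\eps$ is a Bernoulli measure times the area on a thin strip of the leaves of a lamination.

\subsection{Statement of the main results}

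Let $\mathcal P$ be the space of potentials $(1-\cos q)P_0(\ph,t)+\sin q\,P_1(\ph,t)$, where $P_0,P_1$ are real trigonometric polynomials of degree at most $2$ in each variable.

\begin{prop}\label{p:generic}
\begin{enumerate}
\item[(i)] The set of pairs $(I,H_1)$ satisfying {\rm[M]} is open, for the $C^3$ topology on compact sets.
\item[(ii)] For every $H_1$ and almost every $P\in\mathcal P$, the perturbation $H_1+P$ satisfies {\rm[M]} at every $I\in\R$.
\item[(iii)] If {\rm[M]} holds at every $I$, then a rule exists.
\end{enumerate}
\end{prop}

Thus a rule exists for a residual set of smooth or analytic perturbations or potentials. It also exists for almost every trigonometric polynomial of any given degree $d\ge2$. On a compact range of actions, [M] is an open and dense condition.

We say that $\mathcal I^\eps$ \emph{converges} to $X$ if, for every $R>|I^*|$, the processes stopped on leaving $(-R,R)$ converge in law in $C[0,\infty)$. If $X$ does not explode, for example if $b=0$, this implies convergence without stopping.

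\begin{thm}\label{t:main}
Suppose $H_1$ admits a rule, as a generic $H_1$ does. Put $\sigma^2=\av a/10>0$. There is a smooth function $b$, depending only on $H_1$ and the rule, such that for every $I^*\in\R$ the measures $\mu^\eps$ are supported in $D_\eps(I^*)$, and under them $\mathcal I^\eps$ converges to the diffusion \eqref{SDE}.

For a Bernoulli rule, $b=\frac12(\sigma^2)'$. For any rule, every prescribed smooth drift is obtained after a correction of order $\eps$ to the weights $\rho_j$.
\end{thm}

For perturbations of the kind considered in \cite{KZZ} the rule can be taken to be Bernoulli.

\begin{cor}\label{c:bern}
Let $d\ge2$. For almost every trigonometric polynomial of degree at most $d$ near $(1-\cos q)\cos t$ there is a Bernoulli rule with four equal weights. The unstopped process $\mathcal I^\eps$ converges in law to the diffusion on $\R$ with generator $\frac12\partial_I(\sigma^2\partial_I)$.
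\end{cor}

For Lebesgue measure the answer is different. Note that for a potential the function $M_0(t)=\av{M^+}$ does not depend on $I$.

\begin{thm}\label{t:false}
Let $V(q,\ph,t)$ be a trigonometric polynomial with nonconstant $M_0$, and let $\nu>0$. There is $I_V\ge0$ such that for almost every $I^*$ with $|I^*|\ge I_V$ there are $c>0$, $r<\infty$ and a $C^r$ neighbourhood $\mathcal U$ of $V$, among all smooth perturbations, with the following property.

For each $H_1\in\mathcal U$ there is a sequence $\eps_n\to0$ such that at least the fraction $c$ of the volume of $D^\nu_{\eps_n}(I^*)$ consists of initial conditions with
\[
|I(t)-I^*|\le\eps_n/c\qquad\text{for all }t\in\R .
\]
If $V$ does not depend on $\ph$, one can take $I_V=0$.
\end{thm}

Along $\eps_n$ every limit law of $\mathcal I^\eps(s)$ has an atom at $I^*$, whereas a diffusion with $\sigma>0$ has none. Hence \emph{Conjecture \ref{conj} is false}. Its conclusion fails for Arnold's example and for all trigonometric polynomials outside a proper linear subspace. It fails for an open and dense set of smooth potentials, and for an open set of general perturbations. Changing the radius $\sqrt\eps$ by a constant factor does not help.

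\medskip
Theorem \ref{t:main} is proved in three steps.
\begin{enumerate}
\item ({\bf A separatrix map}) We write the return map in Fenichel coordinates. The dynamics on the invariant cylinder is not normalized, so the formulas hold at resonances too.
\item ({\bf A lamination and a skew product}) We realize the allowed sequences of loops by true orbits. This gives a skew product of cylinder maps that preserve area up to an error of about $\eps^4$.
\item ({\bf Passage through resonances}) By preservation of area, the jumps of $I$ are nearly martingale differences both forward and backward in time. Comparing the two martingales shows that resonances neither hold the orbit nor push it to one side.
\end{enumerate}

\subsection{Remarks on Theorems \ref{t:main} and \ref{t:false}}

\begin{itemize}
\item The proof of Theorem \ref{t:main} is local in $I$. If [M] holds on an interval, it gives convergence up to the exit from any compact subinterval. In Arnold's own example [M] holds on an open set that contains all irrational $I$, and fails at $I=0$.

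\item Our measures differ from those of \cite{KZZ}, and $b,\sigma$ depend on the rule. Two global branches never satisfy [R2], which is why Corollary \ref{c:bern} uses four. We also need the initial point to be spread over a strip of the leaf.

\item The measures $\mu^\eps$ are singular. We do not decide whether some fixed positive fraction of $D_\eps(I^*)$ diffuses, which is the variant proposed in \cite{KZZ} after the conjecture.

\item The comparison of forward and backward martingales goes back to Lyons and Zheng \cite{LZ}; see also \cite{FPS}. Invariant measures and Dirichlet forms were used for Freidlin--Wentzell averaging in \cite{BR}. We need an exponential version of the comparison, because our initial density is of order $1/\eps$.

\item Islands of stability near separatrices are known for area-preserving maps \cite{ST,SV} and slow--fast systems \cite{NSTV}. For Theorem \ref{t:false} they must survive the coupling to a rotor whose rescaled twist tends to zero, and must fill a fixed part of a window of width $\eps$.
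\end{itemize}

Section \ref{s:sep} contains the separatrix map and the proof of Proposition \ref{p:generic}. Section \ref{s:lam} constructs the measures. Theorem \ref{t:main} and Corollary \ref{c:bern} are proved in Section \ref{s:diff}, and Theorem \ref{t:false} in Section \ref{s:isl}. Appendix \ref{app} states a limit theorem and a KAM theorem that we quote.

\section{A separatrix map}\label{s:sep}

Separatrix maps for \eqref{H} were developed in \cite{T1,GKZ}. We derive the version we need.

Fix $R$ and a large $r$. ``Smooth'' means $C^r$, and a bounded number of derivatives may be lost without comment. We write $\tO(\delta)$ for a quantity bounded by $CL^C\delta$, with $C$ independent of $\eps$. We modify $H_1$ on $|I|>R+4$ so that it vanishes for large $|I|$.

\subsection{Coordinates near the invariant cylinder}

We use the theory of normal hyperbolicity \cite{Fe,HPS,DLS} in the following form. For $|\eps|\le\eps_0(R,r)$ the cylinder $\{p=q=0\}$ continues to an invariant graph $\Lambda_\eps$. Its local stable and unstable manifolds $W^s,W^u$ carry projections $\pi^s,\pi^u$ onto $\Lambda_\eps$, along the strong fibres, which commute with the flow. All these objects are $C^r$, jointly with $\eps$.

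The area form induced on a time slice of $\Lambda_\eps$ is $(1+O(\eps^2))\,dI\wedge d\ph$. We make it standard by replacing $I$ on $\Lambda_\eps$ with the integral of the density from $0$ to $I$. Let $\Phi^{t,t'}$ be the flow on $\Lambda_\eps$ from time $t$ to $t'$, and let $Z_\eps$ be its vector field. The map $\Phi=\Phi^{0,2\pi}$ is exact symplectic.

Near the saddle take Moser's coordinates
\[
x=(p+q)/\sqrt2+\dots,\qquad y=(p-q)/\sqrt2+\dots,
\]
in which the pendulum energy $h=xy+O(x^2y^2)$ is a function of $xy$. After a change of order $\eps$ we have $W^s=\{x=0\}$ and $W^u=\{y=0\}$. Now replace $z$ by
\[
\pi^u(x,0,z,t)+\pi^s(0,y,z,t)-\pi^u(0,0,z,t).
\]
The new $z$ equals $\pi^u$ on $W^u$ and $\pi^s$ on $W^s$. It differs from $(I,\ph)$ by $O(\eps(|x|+|y|+\eps))$. The equations become
\begin{equation}\label{Fen}
\dot x=(1+a_1)x,\qquad\dot y=-(1+a_2)y,\qquad\dot z=Z_\eps(z,t)+\eps xy\,a_3 .
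\end{equation}
The $a_i$ are smooth, and $a_1,a_2$ are sums of smooth multiples of $xy$ and of $\eps$.

For a small fixed $\delta$ put $\Sigma^{\rm out}_\pm=\{x=\pm\delta\}$ and $\Sigma^{\rm in}_\pm=\{y=\pm\delta\}$. On these sections we use the coordinates
\[
w=xy,\qquad\zeta=\Phi^{t,0}z,\qquad\tau=t+\text{const}.
\]
The constants are chosen so that on an unperturbed separatrix $\tau$ is the moment when $q=\pi$.

\subsection{Formulas for the separatrix map}

Write $X_m=(-\partial_\ph m,\partial_Im)$ for the Hamiltonian vector field of $m$ on $\A$.

\begin{lem}\label{l:loop}
For bounded $\tau$ and small $w$, the flow maps $\Sigma^{\rm out}_\pm$ to $\Sigma^{\rm in}_\pm$ by
\[
w'=w+\eps\big(\partial_\tau m^\pm(\zeta,\tau)+\mathcal R\big),\quad
\zeta'=\zeta+\eps\big(X_{m^\pm(\cdot,\tau)}(\zeta)+\mathcal R\big),\quad
\tau'=\tau+\mathcal R .
\]
Each $\mathcal R$ is a smooth function of $(w,\zeta,\tau,\eps)$ that vanishes at $w=\eps=0$.
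\end{lem}

\begin{proof}
The transition takes bounded time, so it is smooth. For $\eps=0$ it preserves $w$ and $\zeta$. The terms of order $\eps$ at $w=0$ are given by Melnikov's computation, which we recall.

Let $F$ be one of the unperturbed integrals $h$, $I$, $\ph-It$. For $P\in W^u$, the difference $F(P)-F(\pi^uP)$ is the integral over the past of the difference of $\dot F$ along the two orbits. The analogous formula holds on $W^s$. To first order we may integrate along unperturbed orbits. If $g(s)$ is the integrand in \eqref{Mel}, the three differences of $\dot F$ are
\begin{equation}\label{rates}
\eps(\D g-\partial_sg),\qquad-\eps\partial_\ph g,\qquad\eps(\partial_I+\tau\partial_\ph)g .
\end{equation}
On $\Lambda_\eps$ we have $h=O(\eps^2)$. On a section, a change of order $\eps$ in $w$ changes $h$ by the same amount and leaves $(I,\ph)$ fixed, up to $O(\eps^2)$. Integrating \eqref{rates} over $\R$ now gives the formulas.
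\end{proof}

On a compact part of a branch $j$, the equations $w=w'=0$ determine $\tau=\tau_j^\eps(\zeta)$ near $\tau_j(\zeta)$. They also determine the \emph{scattering map}
\[
\zeta'=S_j(\zeta)=\zeta+\eps X_{m_j}(\zeta)+O(\eps^2),
\]
which is smooth in $(\zeta,\eps)$. By \cite{DLS} it is symplectic, and it is exact when $U_j=\A$.

\begin{lem}\label{l:pass}
Suppose an orbit crosses $\Sigma^{\rm in}_\pm$ at time $t'$ with coordinates $w',z',\tau'$, where $\eps^{11}\le|w'|\le C\eps$. Then it reaches $\Sigma^{\rm out}_+\cup\Sigma^{\rm out}_-$ at a time $t^+$, with
\begin{gather*}
\tau^+=\tau'+\log\frac{32}{|w'|}+\tO(\eps),\qquad w^+=w'(1+\tO(\eps)),\\
z^+=\Phi^{t',t^+}z'+\tO(\eps|w'|).
\end{gather*}
Moreover, $\Phi^{t,t'}z=(I,\ph+I(t'-t))+\tO(\eps)$ for $|t'-t|\le CL$. The same bounds hold for the derivatives of the remainders in $\log|w'|$, $\log\eps$, the point of $\A$ and the times.
\end{lem}

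\begin{proof}
Use the variables $(\log|x|,\log|y|,I,\ph)$. While $|xy|\le2C\eps$, system \eqref{Fen} differs from the affine system with right side $(1,-1,0,I)$ by terms of size $O(\eps)$. The same holds for their derivatives in these variables, in $t$ and in $\log\eps$.

Over a time $O(L)$ the affine flow has differential $O(L)$, and $\eps L^2\to0$. Apply variation of constants to the system and then successively to its variational equations. It shows that the two flows differ by $\tO(\eps)$, with derivatives. This gives the formulas for $\tau^+$, $w^+$ and $\Phi$. The constant $32$ is that of the free pendulum.

Finally, $\frac d{dt}\Phi^{t,t^+}z(t)=d\Phi^{t,t^+}\cdot\eps xy\,a_3=\tO(\eps|w'|)$, with derivatives. Integration gives the formula for $z^+$.
\end{proof}

\subsection{Properties of the Melnikov potential}\label{s:gen}

\begin{proof}[Proof of Proposition \ref{p:generic}]
(i) Nondegenerate critical points persist. So $v_{\max}$ is lower semicontinuous and $v_{\min}$ is upper semicontinuous, jointly in $(z,H_1)$. We claim that [M] at $I$ is equivalent to the existence of a smooth $g(\ph)$ with
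\begin{equation}\label{between}
v_{\min}<g<v_{\max},\qquad\av g=0 .
\end{equation}
Clearly \eqref{between} implies [M]. Conversely, under [M] the continuous functions strictly between $v_{\min}$ and $v_{\max}$ form a convex set, which is nonempty by a partition of unity. By monotone approximation of semicontinuous functions, their means come arbitrarily close to $\av{v_{\min}}$ and to $\av{v_{\max}}$. So one of them has mean zero, and we mollify it. By compactness of $\T$, condition \eqref{between} is open.

(ii) Let $x=k_1I+k_2$. The harmonic $e^{i(k_1\ph+k_2t)}$ of $P_0$ enters $M^\pm$ with the factor $2\pi x/\sinh(\pi x/2)$, which never vanishes. The same harmonic of $P_1$ enters with the factor $\mp2\pi ix/\cosh(\pi x/2)$. At each $I$ we therefore have two kinds of freedom.
\begin{itemize}
\item Either one of $M^\pm$ can be changed by any trigonometric polynomial of degree at most $2$ in each variable. Such polynomials realize any $3$-jet at a point, and any pair of gradients at two distinct points.
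\item With $M^+$ fixed, $M^-$ can be changed by any such polynomial that has no harmonic with $x=0$. These realize any gradient at a point.
\end{itemize}
Suppose a system of equations is affine in $P$ with surjective linear part, and has more equations than other unknowns. By Sard's theorem it has no solution for almost every $P$. So for almost every $P$ the following statements hold, with $\nabla=\nabla_{\ph,t}$.
\begin{enumerate}
\item[(a)] For every $I$, the maxima of $M^+(I,\cdot)$ on $\T^2$ are nondegenerate. Indeed, otherwise $\nabla M^+=0$, $\nabla^2M^+e=0$ and $\nabla^3M^+(e,e,e)=0$ for a unit vector $e$. These are five equations in four unknowns.
\item[(b)] For every rational $I$, the functions $\D M^\pm,\D^2M^\pm,\D^3M^\pm$ have no common zero. For each such $I$ and each sign these are three equations in two unknowns.
\item[(c)] For every rational $I$ and every $\ph$, two critical points of $m^+(z,\cdot)$ that are distinct on $\T^2$ and one critical point of $m^-(z,\cdot)$ never all have the same slope. These are five equations in $(\ph,\tau_1,\tau_2,\tau_3)$.
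\end{enumerate}

Let $I$ be irrational. By (a), for small $\kappa>0$ there are points near a maximum with $\nabla M^+=\pm\kappa(1,-I)$. At these points $\D M^+=0$, $\D^2M^+<0$ and $\partial_\ph M^+=\pm\kappa$. Every line of direction $(I,1)$ passes arbitrarily close to them. Hence $v_{\min}\le-\kappa$ and $v_{\max}\ge\kappa$.

Let $I$ be rational, so that $m^\pm$ are periodic in $\tau$. The functions
\[
u_1=\max_\tau m^+,\qquad u_2=\min_\tau m^+,\qquad u_3=\max_\tau m^-
\]
are Lipschitz and periodic in $\ph$. By (b) the extremal points are nondegenerate. By (c) their slopes are not all equal, so $v_{\min}<v_{\max}$. Almost everywhere these slopes are the derivatives $u_i'$. Thus $(u_1'+u_2'+u_3')/3$ lies strictly between $v_{\min}$ and $v_{\max}$ almost everywhere. Its mean is zero, and [M] follows.

(iii) By a partition of unity in $I$ there is a smooth $g(z)$ satisfying \eqref{between} for all $I$. Put $\bar m=\int_0^\ph g$. Fix $z$. We claim that $d\bar m(z)$ is interior to the convex hull of the covectors $d_zm^\pm(z,\tau)$, taken over the nondegenerate critical points.

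Choose two such points with slopes $v'<g(z)<v''$. One of the slopes, say $v'$, is not zero. There are times $s_n\to+\infty$, and also times $s_n\to-\infty$, with $s_n(I,1)\to0$ in $\T^2$. So the first critical point recurs at $\tau=s_n+O(1)$ with slope $v'+o(1)$. There
\[
\partial_Im^\pm=\partial_IM^\pm+\tau\partial_\ph M^\pm=s_n(v'+o(1)).
\]
Hence the closed convex hull contains the strip $\R\,dI+[v',v'']\,d\ph$, which proves the claim.

Finitely many of the covectors already have $d\bar m(z)$ in the interior of their hull. They continue to branches on a disc around $z$. On a smaller disc the linear equations $\sum\rho_j=1$, $\sum\rho_jdm_j=d\bar m$ have a smooth positive solution, and the slopes are not all equal. Multiplying these local weights by a locally finite partition of unity gives a rule.
\end{proof}

\section{Construction of the lamination and of the measures}\label{s:lam}

\subsection{Existence of the skew product}

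Fix a rule. Let $\mathcal J$ be the finite set of branches for which $\operatorname{supp}\rho_j$ meets $\{|I|\le R+2\}$. Put
\[
N=\lceil10L/2\pi\rceil,\qquad T(I,\ph)=(I,\ph+2\pi NI),\qquad F_j=\Phi^N\circ S_j .
\]
Given $\om\in\mathcal J^\Z$, we look for an orbit whose $k$-th loop follows the branch $\om_k$ at time $2\pi Nk+O(1)$. We write the return map in Shilnikov's cross form, as in \cite{GT}.

Let $(\eps^5u_k,z_k,\tau_k)$ be the coordinates $(w,\zeta,\tau)$ on $\Sigma^{\rm out}$ before the $k$-th loop, with time counted from $2\pi Nk$. We require $|u_k|\le1$ and $|\tau_k|\le\tau_*$, where $\tau_*$ is a large constant.

By Lemma \ref{l:pass}, prescribing $\tau_{k+1}$ determines $\log|w'|$ after the $k$-th loop. The sign of $w'$ is $\varsigma_{\om_k}\varsigma_{\om_{k+1}}$. So $w'$ and $w^+$ are functions of $(\zeta',\tau',\tau_{k+1})$ with $C^1$ norm $\tO(\eps^{10})$. Divide the first equation of Lemma \ref{l:loop} by $\eps$ and solve it for $\tau_k$. We obtain
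\begin{equation}\label{cross}
\tau_k=\tau^\eps_{\om_k}(z_k)+e^1,\qquad u_{k+1}=e^2,\qquad z_{k+1}=F_{\om_k}(z_k)+e^3 ,
\end{equation}
where $e=e_{\om_k\om_{k+1}}(u_k,z_k,\tau_{k+1})$ has $C^1$ norm $\tO(\eps^4)$.

These equations describe a true transition when $z_k$ lies in a fixed neighbourhood $U'_{\om_k}$ of $\operatorname{supp}\rho_{\om_k}\cap\{|I|\le R+2\}$. We extend $\tau_j^\eps$, $e$ and $F_j-T$ to all of $\A$ by cutting them off outside $U_j'$. Since $F_j-T=\tO(\eps)$ in $C^1$, the extended $F_j$ are diffeomorphisms with $\|dF_j^{\pm1}\|\le CL$.

\begin{prop}\label{p:lam}
For every $\om\in\mathcal J^\Z$ and $z\in\A$, system \eqref{cross} has a unique solution with $z_0=z$. The following estimates are uniform in $\om$ and in the indices.
\begin{enumerate}
\item[(a)] We have $z_{k+1}=f_{\vartheta^k\om}(z_k)$, where $\vartheta$ is the shift. The map $f_\om$ is a homeomorphism, and $f_\om-F_{\om_0}=\tO(\eps^4)$ in the Lipschitz norm.
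\item[(b)] Let $n\ge0$. If two solutions have the same $z_0$ and the same $\om_k$ for all $k<n$, their points $z_n$ differ by $\tO(\eps^4)$.
\item[(c)] Let $m\le n$. If two solutions have the same $z_n$ and the same $\om_k$ for all $k\ge m$, their points $z_m$ differ by $\tO(\eps^4)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta=\tO(\eps^4)$ bound the $C^1$ norms of the functions $e$. Let $B=CL$ bound the Lipschitz constants of $F_j^{\pm1}$ and $\tau_j^\eps$. Consider the complete space of sequences $\mathbf e=(e_k)$ with $|e_k|\le\eta$, with the distance given by
\[
\|\mathbf e\|=\sup_k(2B)^{-|k|}|e_k| .
\]
Given $z_0$ and $\mathbf e$, formulas \eqref{cross} with $e_k$ in place of $e$ define $(u_k,z_k,\tau_k)$ for all $k\in\Z$. By induction in both directions, variations of the data satisfy
\begin{equation}\label{vary}
|\delta z_k|\le2B(2B)^{|k|}\big(|\delta z_0|+\|\delta\mathbf e\|\big).
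\end{equation}
Therefore $\hat e_k=e_{\om_k\om_{k+1}}(u_k,z_k,\tau_{k+1})$ defines a map $(z_0,\mathbf e)\mapsto\hat{\mathbf e}$ with Lipschitz constant $CB^3\eta=\tO(\eps^4)$. It has a unique fixed point $\mathbf e$, which is $\tO(\eps^4)$-Lipschitz in $z_0$. This gives existence, uniqueness and (a).

In (b) we may assume $n\ge1$. The two contractions have the same components $\hat e_k$ for $k\le n-2$. So they differ by at most $2\eta(2B)^{1-n}$, and their fixed points differ by at most twice that. The point $z_n$ is the same function of $(z_0,\mathbf e)$ for both sequences, so \eqref{vary} gives (b).

For (c), shift the indices so that $n=0$. The two contractions agree for $k\ge m$, and we conclude in the same way.
\end{proof}

For a Bernoulli rule, the points $(\eps^5u_0,z_0,\tau_0)$ with fixed $\om$ form a Lipschitz cylinder. These cylinders are the leaves of a lamination like that of \cite{KZZ}, invariant until the action leaves the range considered.

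\subsection{The measures}\label{s:measure}

Let $R>|I^*|+1$ and let $c(I)$ be smooth. The weights
\[
\rho_j^\eps=\rho_j(1+\eps c\,v_j)
\]
sum to $1$ by [R1], and are nonnegative on $|I|\le R+2$. The measures of Theorem \ref{t:main} correspond to $c=0$. Other $c$ give the corrected weights.

Fix a symbol $j_*$ and any past $(\om_k)_{k<0}$. Choose $z$ uniformly in the strip $|I-I^*|\le\eps/2$ and put $z_0=\Phi^{\lfloor N/2\rfloor}z$. The density of $z_0$ is at most $1/\eps$.

Let $\tilde z_k=(\tilde I_k,\tilde\ph_k)$ be the value that $z_k$ takes when all symbols in positions $\ge k$ are replaced by $j_*$. It is measurable for $\mathcal F_k$, the $\sigma$-algebra generated by $z_0,\om_0,\dots,\om_{k-1}$. Let $n^*$ be the first $k$ with $|\tilde I_k|>R$. Choose the symbols successively by
\[
\mathbb P(\om_k=j\mid\mathcal F_k)=\rho_j^\eps(\tilde z_k),\qquad0\le k<n^* .
\]
Later symbols play no role. For a Bernoulli rule with $c=0$ we keep choosing them independently with the same law. Since our estimates are uniform in the past, the past may then be chosen in the same way. By Proposition \ref{p:lam},
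\begin{equation}\label{step}
\tilde z_k=z_k+\tO(\eps^4),\qquad\tilde z_{k+1}=F_{\om_k}(\tilde z_k)+\tO(\eps^4).
\end{equation}
Thus $z_k\in U'_{\om_k}$ for $0\le k<n^*$, and these steps form a true orbit of \eqref{H}. During step $k$ its action is $\tilde I_k+\tO(\eps)$.

Let $\mu^\eps$ be the law of the point of this orbit at time $-2\pi\lfloor N/2\rfloor$. By \eqref{Fen}, at that time $|x|\asymp\eps^5$, $|y|=\tO(\eps^4)$, and the central coordinate is $z+O(\eps^2)$. So the point lies in $D_\eps(I^*)$.

We shall prove convergence up to the exit from $(-R+1,R-1)$, for each fixed $R$. Letting $R=R(\eps)$ grow slowly enough then gives one family $\mu^\eps$ for all ranges.

\section{The diffusion limit for the skew product}\label{s:diff}

Let $\bar S$ be the time-$\eps$ map of $X_{\bar m}$. On $U_j'$ split one step into a random kick and a common exact symplectic map:
\[
F_j=\bar F\circ K_j,\qquad K_j=\bar S^{-1}S_j,\qquad\bar F=\Phi^N\bar S .
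\]
The kicks are smooth in $(z,\eps)$. With $Y_j=X_{m_j-\bar m}$ we have
\[
K_j=\mathrm{id}+\eps Y_j+O(\eps^2),\qquad\Delta_j:=I\circ K_j-I=\eps v_j+\eps^2\beta_j+O(\eps^3).
\]
The coefficients $\beta_j$ are found from variational equations along unperturbed orbits, on which $I$ is constant. So they are $C^\infty$ and do not depend on $R$ or $r$. Put $\beta=\sum\rho_j\beta_j+c\,a$.

By [R1], $\sum\rho_jY_j=0$. Since $\operatorname{div}Y_j=0$, also $\sum Y_j\cdot\nabla\rho_j=0$. Hence on $|I|\le R+1$
\begin{align}
\sum\rho_j^\eps&=1,&\sum\rho_j^\eps\Delta_j&=\eps^2\beta+O(\eps^3),\label{fw}\\
\sum\rho_j^\eps\circ K_j^{-1}&=1+O(\eps^2),&\sum(\rho_j^\eps\Delta_j)\circ K_j^{-1}&=O(\eps^2).\label{bw}
\end{align}
Fix $S>0$ and put $\bar n=\min(n^*,\lfloor S\eps^{-2}\rfloor)$. ``With high probability'' means with probability tending to $1$ as $\eps\to0$.

\subsection{Forward and backward estimates}

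\begin{lem}\label{l:exp}
Let $\psi_j$ be functions on $\operatorname{supp}\rho_j\cap\{|I|\le R+2\}$ with Lipschitz norm at most $1$. Suppose that one of the inequalities
\[
\text{\rm(F)}\quad\sum_j\rho_j^\eps e^{\psi_j}\le1+C\eps^2,\qquad
\text{\rm(B)}\quad\sum_j(\rho_j^\eps e^{\psi_j})\circ K_j^{-1}\le1+C\eps^2
\]
holds throughout $|I|\le R+1$. Then with high probability
\[
\sum_{k<n}\psi_{\om_k}(\tilde z_k)\le4L\qquad\text{for all }n\le\bar n .
\]
\end{lem}

\begin{proof}
By Markov's inequality and a union bound over $n\le S\eps^{-2}$, it suffices to show
\[
E_n:=\E\Big[1_{n\le n^*}\exp\sum_{k<n}\psi_{\om_k}(\tilde z_k)\Big]=O(1/\eps).
\]
Under (F), successive conditioning gives $E_n\le(1+C\eps^2)^n$.

Assume (B). Let $g_j$ be $\rho_j^\eps e^{\psi_j}$ times a cutoff that equals $1$ on $|I|\le R$ and $0$ on $|I|\ge R+\frac12$. Then
\[
E_n\le\frac1\eps\sum_{\om_0,\dots,\om_{n-1}}\int_\A\prod_{k<n}g_{\om_k}(\tilde z_k)\,dz_0 .
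\]
Complete each word by the fixed past and by $j_*$ in the future, and change the variable from $z_0$ to $z_n$. Where the integrand is not zero, every $z_k$ with $0\le k<n$ lies in $U'_{\om_k}$, and there $F_{\om_k}$ preserves area. By Proposition \ref{p:lam}(a) the Jacobian is $(1+\tO(\eps^4))^n\ge\frac12$ almost everywhere on this set. Also $z_n$ lies in $\{|I|\le R+1\}$.

Fix $z_n$. Let $\hat z_{k+1}$ be the value that $z_{k+1}$ takes, for this $z_n$, when $\om_0,\dots,\om_k$ are replaced by $j_*$. It depends only on $z_n$ and $\om_{k+1},\dots,\om_{n-1}$. By Proposition \ref{p:lam}(c) and \eqref{step},
\[
g_{\om_k}(\tilde z_k)\le g_{\om_k}(F_{\om_k}^{-1}\hat z_{k+1})+\eps^3 .
\]
In the product of the right sides, $\om_0$ appears only in the factor $k=0$. By (B), applied at $\bar F^{-1}\hat z_1$, the sum of this factor over $\om_0$ is at most $1+C'\eps^2$. Now sum over $\om_1$, and so on. The total is at most $(1+C'\eps^2)^n=O(1)$. Integrating over $z_n$ finishes the proof.
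\end{proof}

From now on only the adapted points occur, and we write $z_k=(I_k,\ph_k)$ for $\tilde z_k$. The next estimate is the key one. Its right side contains no derivative of $u$.

\begin{lem}\label{l:key}
Let $u:\R\to[-1,1]$ and $\lambda$ be nonrandom, possibly depending on $\eps$, with $\|u\|_{C^2}\le\eps^{-1/4}$ and $1\le\lambda\le\eps^{-1/4}$. With high probability, for all $n\le\bar n$,
\[
\Big|\eps^2\sum_{k<n}u'(I_k)\,a(z_k)\Big|\le C\Big(\frac L\lambda+\lambda\eps^2\sum_{k<n}|u(I_k)|\Big).
\]
\end{lem}

\begin{proof}
Use $e^x\le1+x+x^2$ for $|x|\le1$. By \eqref{fw}, for a large constant $C_1$ the functions
\[
\psi_j=\pm\lambda u(I)\Delta_j-C_1\lambda^2\eps^2|u(I)|
\]
satisfy (F). The same functions with $u(I+\Delta_j)$ in place of $u(I)$ satisfy (B). This follows from \eqref{bw}, because $u(I+\Delta_j)\circ K_j^{-1}=u(I)$ does not depend on $j$.

Write $d_k=\Delta_{\om_k}(z_k)$. Apply Lemma \ref{l:exp} to these four families, divide by $\lambda$ and subtract. With high probability, for all $n\le\bar n$,
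\[
\Big|\sum_{k<n}\big(u(I_k+d_k)-u(I_k)\big)d_k\Big|
\le\frac{8L}\lambda+2C_1\lambda\eps^2\sum_{k<n}|u(I_k)|+O(\eps^{1/2}).
\]
The sum on the left is $\eps^2\sum u'(I_k)v_{\om_k}(z_k)^2+O(\eps^{3/4})$. Replacing $v_{\om_k}(z_k)^2$ by its conditional mean $a(z_k)+O(\eps)$ changes it by a martingale with $L^2$ norm $O(\eps^{3/4})$. By Doob's inequality this martingale stays below $\eps^{1/2}\le L/\lambda$ with high probability.
\end{proof}

\subsection{The resonant zones}

Put $\ell=\eps^{1/200}$ and $Q=\ell^{-1/4}$. Let $d(I)$ be the distance from $I$ to the set
\[
\{i/(kN):\ i\in\Z,\ 1\le k\le Q\}.
\]
The resonant zone $\mathcal Z=\{|I|\le R+2:\ d(I)\le3\ell\}$ has length $\tO(Q^2\ell)=\tO(\ell^{1/2})$. Choose $\chi:\R\to[0,1]$ with $\chi=0$ where $d\le\ell$, $\chi=1$ where $d\ge3\ell$, and $\chi^{(m)}=O(\ell^{-m})$.

\begin{lem}\label{l:res}
With high probability
\[
\eps^2\#\{k<\bar n:I_k\in\mathcal Z\}=\tO(\ell^{1/2}),\qquad
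\max_{n\le\bar n}\Big|\eps^2\sum_{k<n}\chi'(I_k)a(z_k)\Big|=\tO(\ell^{1/4}).
\]
\end{lem}

\begin{proof}
Take a bump function $\chi_1\ge1_{\mathcal Z}$ with $\ell\le\int\chi_1=\tO(\ell^{1/2})$ and $\chi_1'=O(1/\ell)$. Apply Lemma \ref{l:key} with $u(I)=\int_{-\infty}^I\chi_1/\int\chi_1$ and $\lambda=1$. By [R2], $a$ is bounded below on $|I|\le R$, and the first estimate follows. Then apply Lemma \ref{l:key} with $u=1-\chi$ and $\lambda=\ell^{-1/4}$, and use the first estimate.
\end{proof}

\subsection{Averaging outside the resonant zones}

\begin{lem}\label{l:int}
There is a function $G$ on $\{|I|\le R+1\}$ with
\[
\Big\|G-\int_0^I\chi\Big\|_{C^3}\le\eps^{1/2},\qquad G\circ\bar F=G+O(\eps^{5/2})\ \text{ on }|I|\le R+\tfrac12 .
\]
\end{lem}

\begin{proof}
By Lemma \ref{l:pass}, $\bar F=T+(f,g)$ with $f,g=\tO(\eps)$ in $C^r$. Let $f_1,g_1$ be their Fourier truncations in $\ph$ at degree $Q/2$. For large $r$ the truncation errors are $O(\eps^3)$.

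Where $d\ge\ell/4$ we have $|e^{2\pi ikNI}-1|\ge|k|N\ell$ for $1\le|k|\le Q$. So for a trigonometric polynomial $F$ in $\ph$ of degree at most $Q$, the equation
\[
A\circ T-A=\av F-F
\]
has there a solution of the same degree with $\|A\|_{C^m}\le C\ell^{-m-2}\|F\|_{C^m}$. Let $A_1$ be the solution for $f_1$. Let $A_2$ be the solution for $f_2=(\nabla A_1\circ T)\cdot(f_1,g_1)$. Then
\[
\|A_1\|_{C^4}=\tO(\eps\ell^{-6}),\qquad\|f_2\|_{C^3}+\|A_2\|_{C^3}=\tO(\eps^2\ell^{-11}).
\]
The function $A=I+A_1+A_2$ is $\eps^{0.9}$-close to $I$ in $C^3$. Where $d\ge\ell/3$, Taylor's formula gives
\[
A\circ\bar F-A=E(I)+O(\eps^{2.8}),\qquad E=\av f+\av{f_2}.
\]

We remove $E$ by Moser's intersection argument. Exactness of $\bar F$ gives $\av f=-\av{f\partial_\ph g}$, so $\|E\|_{C^1}\le\eps^{1.9}$. If $d(I_0)\ge\ell/2$, the curve $\{A=I_0\}$ is a graph within $\eps^{0.9}$ of $\{I=I_0\}$. By exactness it meets its image, so $A\circ\bar F=A$ at one of its points. Hence $E(I_0)=O(\eps^{2.8})$.

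Put $G=\int_0^A\chi$ where $d\ge\ell/2$, and $G=\int_0^I\chi$ elsewhere. The two formulas agree where $\ell/2\le d\le0.9\ell$. Moreover, $G$ is locally constant where $d\le0.9\ell$. Both assertions follow.
\end{proof}

\begin{lem}\label{l:avg}
For every smooth $F$ on $\A$,
\[
\max_{n\le\bar n}\Big|\eps^2\sum_{k<n}\big(F(z_k)-\av F(I_k)\big)\Big|\to0\quad\text{in probability}.
\]
\end{lem}

\begin{proof}
We may assume $\av F=0$. Let $m=\lceil\ell^{-2}\rceil$. Up to $O(m)$, the sum equals
\[
\sum_{k\le n-m}\frac1m\sum_{i<m}F(z_{k+i}).
\]
By \eqref{step}, $z_{k+i}=T^iz_k+\tO(m^2\eps)$. If $I_k\notin\mathcal Z$, sum the geometric series for each harmonic of degree at most $Q$. The inner average is then $O(1/(m\ell)+1/Q)+\tO(m^2\eps)=o(1)$. The remaining $k$ are negligible by Lemma \ref{l:res}.
\end{proof}

\subsection{Proofs of Theorem \ref{t:main} and Corollary \ref{c:bern}}

\begin{proof}[Proof of Theorem \ref{t:main}]
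Put $X_k=G(z_k)$. Then $X_k=I_k+o(1)$ uniformly, since $\mathcal Z$ is short. For $k<\bar n$, \eqref{step} and Lemma \ref{l:int} give
\[
X_{k+1}-X_k=G(K_{\om_k}z_k)-G(z_k)+O(\eps^{5/2})=O(\eps).
\]
Expand to second order. Since $\sum\rho_j^\eps(K_j-\mathrm{id})=O(\eps^2)$, replacing $G$ by $\int_0^I\chi$ changes the conditional mean and variance by $O(\eps^{5/2})$. By \eqref{fw},
\begin{align*}
\E[X_{k+1}-X_k\mid\mathcal F_k]&=\eps^2\big(\beta\chi+\tfrac12a\chi'\big)(z_k)+O(\eps^{5/2}),\\
\operatorname{Var}[X_{k+1}-X_k\mid\mathcal F_k]&=\eps^2(a\chi^2)(z_k)+O(\eps^{5/2}).
\end{align*}
Sum over $k<n\le\bar n$. By Lemma \ref{l:res} we may drop the term with $\chi'$ and replace $\chi$ by $1$. By Lemma \ref{l:avg} we may then replace $\beta(z_k)$ and $a(z_k)$ by $\av\beta(X_k)$ and $\av a(X_k)$. All errors tend to zero in probability, uniformly in $n$.

Modify $\av\beta$ and $\av a>0$ outside $[-R-1,R+1]$ so that they are constant near infinity. After $n^*$, continue $X_k$ by steps $\eps^2\av\beta\pm\eps\av a^{1/2}$ with independent fair signs. By Theorem \ref{t:EK}, $X_{\lfloor s\eps^{-2}\rfloor}$ converges to the diffusion with drift $\av\beta$ and variance $\av a$.

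The limit is nondegenerate, so stopping at the exit from an interval is almost surely a continuous operation. One step takes time $2\pi N=(10+o(1))L$. Hence $\mathcal I^\eps$ converges, up to its exit from $(-R+1,R-1)$, with
\[
\sigma^2=\tfrac1{10}\av a,\qquad b=\tfrac1{10}\av{\textstyle\sum\rho_j\beta_j}+c\,\sigma^2 .
\]
Every smooth $b$ arises for a suitable $c$.

For a Bernoulli rule each $K_j$ is exact. Write $Y_j=(v_j,y_j)$. Compare the terms of order $\eps^2$ in $\oint I\,d\ph$ over a horizontal circle and over its image. Together with $\operatorname{div}Y_j=0$ this gives
\[
\av{\beta_j}=-\av{v_j\partial_\ph y_j}=\av{v_j\partial_Iv_j}.
\]
Since the $\rho_j$ are constant, $b=\frac12(\sigma^2)'$ when $c=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:bern}]
For a trigonometric polynomial, the Fourier coefficients of $M^\pm$ are Schwartz functions of $k_1I+k_2$. So for $H_1$ near $(1-\cos q)\cos t$, the functions $m^\pm(z,\cdot)$ are $C^2$-close to a positive multiple of $\cos\tau$, uniformly in $z\in\A$. Each has one nondegenerate critical point near $0$ and one near $\pi$. This gives four global branches.

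For almost every $H_1$ their slopes are never all equal. At rational $I$ this is statement (c) in Section \ref{s:gen}. Outside finitely many rationals, $\mathcal P$ changes $M^+$ and $M^-$ independently, up to constants. There the coincidence amounts to seven independent equations in the six unknowns $(I,\ph,\tau_1,\dots,\tau_4)$. So [R2] holds.

Finally, $\sigma$ is bounded. Hence $\int|I|\sigma^{-2}dI$ diverges at both ends, and by Feller's test there is no explosion.
\end{proof}

\section{Islands of stability}\label{s:isl}

In this section we prove Theorem \ref{t:false}. Only the upper separatrix is used. The letter $N$ will denote a different integer, again of order $L$.

\subsection{Elliptic orbits of the limit map}

The function $f=M_0'$ is a nonzero trigonometric polynomial of mean zero. For a parameter $\lambda\in\R$ consider the area-preserving map
\[
\Pi_\lambda(J,t)=(J^+,\ t+\lambda-\log J^+),\qquad J^+=J+f(t)>0 .
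\]

\begin{lem}\label{l:ell}
There are an integer $k_0$, an interval of values of $\lambda$, and points $(J_1,t_1)$ analytic in $\lambda$, such that
\[
\Pi_\lambda^2(J_1,t_1)=(J_1,t_1+2\pi k_0),\qquad0<J_1<\nu^2/8 .
\]
The trace of $d\Pi_\lambda^2$ at these points lies in $(-2,2)$ and has nonzero derivative in $\lambda$.
\end{lem}

\begin{proof}
We first construct a continuous path $(t_1(s),t_2(s))$, $0\le s\le1$, with two properties:
\begin{itemize}
\item $e:=f(t_1)=-f(t_2)$ is positive for $0<s<1$ and vanishes at both ends;
\item $f'(t_1)f'(t_2)$ has opposite signs near the two ends.
\end{itemize}
These properties are unchanged if we replace $f$ by $-f$ and exchange $t_1,t_2$. So assume $\max f\le\max(-f)$.

Let $(l_1,r_1)$ be a component of $\{f>0\}$, with its maximum at $c_1$. Choose an interval $[l_2,c_2]$ on which $-f$ goes from $0$ to $f(c_1)$, staying strictly between these values in the interior.

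We use the mountain climbing lemma \cite{W}. It says that if $F_1,F_2:[0,1]\to[0,1]$ are continuous, piecewise strictly monotone and fix $0$ and $1$, then a path in $\{F_1(x)=F_2(y)\}$ joins $(0,0)$ to $(1,1)$. Applying it twice gives a path from $(l_1,l_2)$ through $(c_1,c_2)$ to $(r_1,l_2)$. Discard the parts before the last visit to the starting point and after the first visit to the end point. Near both ends $f'(t_2)<0$, while $f'(t_1)$ is positive near the start and negative near the end.

For $0<s<1$ define $J_1,J_2,\lambda$ by
\[
J_2-J_1=e,\qquad\log\frac{J_2}{J_1}=2(t_1-t_2)+2\pi k_0,\qquad\lambda=t_2-t_1+\log J_2 .
\]
For a large fixed $k_0$ we have $0<J_1<\nu^2/8$, and both $J_i$ are comparable to $e$. The map $\Pi_\lambda$ sends $(J_1,t_1)$ to $(J_2,t_2)$, and the latter to $(J_1,t_1+2\pi k_0)$. Multiplying the two differentials gives
\[
\operatorname{tr}d\Pi^2_\lambda=2+\frac{f'(t_1)f'(t_2)}{J_1J_2}
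\Big[1-(J_1+J_2)\Big(\frac1{f'(t_1)}+\frac1{f'(t_2)}\Big)\Big].
\]
The zeros of $f$ have finite order, so $e/f'(t_i)\to0$ at both ends. Hence the trace tends to $+\infty$ at one end and to $-\infty$ at the other.

On some subinterval the trace therefore stays in $[-1,1]$ and is not constant. There the periodic point is nondegenerate, so locally it is an analytic function of $\lambda$. On one of these local families the trace is not constant. Restrict to an interval where its derivative does not vanish.
\end{proof}

\subsection{The return map in symplectic coordinates}

Let $\lambda$ range over a compact subinterval of the interval in Lemma \ref{l:ell}. For large $n$ put
\[
\log(32/\eps)=2\pi n+\lambda,\qquad N=2n+k_0 .
\]
Let $\|\cdot\|$ denote the distance to $\Z$. Almost every $I^*$ satisfies $\inf_{k\ge1}k^2\|kI^*\|>0$. For almost every $I^*$ there are also infinitely many $n$ with
\begin{equation}\label{dio}
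\|kNI^*\|\ge k^{-2}/10\qquad\text{for all }k\ge1 .
\end{equation}
Indeed, this condition on $NI^*\bmod1$ defines a set of measure at least $1-\pi^2/30$. Multiplication by $3$ is ergodic on $\R/\Z$, and we can take $N=3^i$ or $N=2\cdot3^i$ according to the parity of $k_0$. We consider only such $I^*$ and $n$.

Introduce a second parameter $I_0$ with $|I_0-I^*|\le2/N$. Below, $\D$ and $M^+$ are taken at $I=I_0$. Let $\hat H_k$, $k\in\Z^2$, be the Fourier coefficients of $H_1(0,0,I_0,\cdot,\cdot)$. Let $W$ be the solution of mean zero of
\[
\D W=\sum_{0<|k|\le N^{1/4}}\hat H_ke^{i(k_1\ph+k_2t)} .
\]
The divisors are bounded below by a constant times $|k|^{-2}$, so $W$ is bounded in every $C^r$ norm. Call a function \emph{negligible} if it is $O(L^{-m})$ for every $m$, together with its derivatives up to order $r$. The omitted Fourier tail is negligible.

Let $U=W+M^u$, where $M^u$ is the integral \eqref{Mel} for $\gamma^+$ taken over $s<0$. On the section $\{q=\pi,\ p>0\}$ put
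\[
\eta=\frac{I-I_0}\eps+\partial_\ph U,\qquad
J=\frac{H_\eps-I_0^2/2-I_0(I-I_0)}\eps-\hat H_0-\D U,\qquad\xi=\ph-I_0t,
\]
with $t$ real. The Poincar\'e--Cartan form $I\,d\ph-H_\eps dt$ differs from $\eps(\eta\,d\xi-J\,dt)$ by a closed form. So the return map is exact symplectic in these coordinates.

\begin{lem}\label{l:ret}
For bounded $(\eta,J)$, with $J+\D M^+$ positive and bounded away from zero, the return map is
\[
\eta^+=\eta-\partial_\ph M^+,\quad J^+=J+\D M^+,\quad t^+=t+2\pi n+\lambda-\log J^+,\quad\xi^+=\xi ,
\]
up to negligible functions of $(\eta,J,\ph,t,I_0,\lambda)$. During the passage near the saddle,
\begin{equation}\label{act}
I=I_0+\eps\big(\eta^+-\partial_\ph W+O(|x|+|y|)+o(1)\big).
\end{equation}
\end{lem}

\begin{proof}
Consider $\hat\eta=(I-I_0)/\eps+\partial_\ph W$ as a function of $t$ and of the Fenichel coordinate $z$. For $I-I_0=O(\eps)$ its derivative along the flow on $\Lambda_\eps$ is negligible, by the choice of $W$.

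Integrate \eqref{rates} over $s<0$. At $q=\pi$, with $w$ and $z$ taken at the preceding crossing of $\Sigma_+^{\rm out}$ and $z$ carried along by $\Phi^{t,t'}$, we get up to $O(\eps^2)$
\[
I(z)=I+\eps\partial_\ph M^u,\qquad
w=H_\eps-I^2/2-\eps H_1(0,0,I_0,\ph,t)-\eps\D M^u .
\]
So at that crossing $\hat\eta=\eta$, $w/\eps=J$ and $\tau$ equals the time $t$ of the section point, up to negligible terms. Now compose Lemmas \ref{l:loop} and \ref{l:pass}. Their errors in $I$ and $w$ are $\tO(\eps^2)$ with derivatives, and remain negligible after division by $\eps$. Formula \eqref{act} follows because $z$ differs from $(I,\ph)$ by $O(\eps(|x|+|y|+\eps))$.
\end{proof}

Take the second return near $(J_1,t_1)$ and subtract $2\pi N$ from $t$. This adds $2\pi NI_0$ to $\xi$. Put
\[
\alpha_2=2\pi(NI_0-\lfloor NI^*\rfloor)\in(-1,2\pi+1).
\]
Choose affine symplectic coordinates centred at $(J_1,t_1)$, smooth in $\lambda$, in which $d\Pi_\lambda^2$ is a rotation by an angle $\alpha_1$. By Lemma \ref{l:ell} we may use $\alpha=(\alpha_1,\alpha_2)$ as the parameter in place of $(\lambda,I_0)$. It ranges over a fixed rectangle.

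For a small $\kappa$ let $(\kappa^2Y_1,\theta_1)$ be the associated symplectic polar coordinates. Put $\eta=\kappa^2Y_2$ and $\theta_2=\xi$. The second return becomes a family $\mathcal T_\alpha$ of exact symplectic maps defined for $(Y,\theta)\in(1,2)^2\times\T^2$.

\begin{lem}\label{l:close}
Let $r$ and $\delta_0>0$ be given. One can choose successively $\kappa$, then $I_V$, then for $|I^*|\ge I_V$ a neighbourhood $\mathcal U$ of $V$, so that the following holds for $H_1\in\mathcal U$ and large $n$.

The family $\mathcal T_\alpha$ is $\delta_0$-close to $(Y,\theta)\mapsto(Y,\theta+\alpha)$ in $C^r$, jointly in $(Y,\theta,\alpha)$. Along the two returns, $|\eta|$, $|\partial_\ph W|$ and $|\partial_IH_1|$ are at most $1/20$. If $V$ does not depend on $\ph$, one can take $I_V=0$.
\end{lem}

\begin{proof}
Replace $M^+$ by $M_0$ in Lemma \ref{l:ret} and drop the errors. The second return is then $\Pi_\lambda^2$ times a rotation of $\xi$. In the new coordinates this is $(Y,\theta+\alpha)+O(\kappa)$ in $C^r$. This fixes $\kappa$.

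The difference $M^+-M_0$ is evaluated at $(I_0,\xi+I_0t,t)$ with $|t|\le CN$. Since $\partial_{\alpha_2}=(2\pi N)^{-1}\partial_{I_0}$, each derivative in $(\xi,t,\alpha_2)$ costs at most a factor $C(1+|I^*|)$. For $H_1=V$ the difference is a finite sum of harmonics with $k_1\ne0$, whose coefficients are Schwartz functions of $k_1I_0+k_2$. So its contribution tends to zero in $C^r$ as $|I^*|\to\infty$, uniformly in $n$. Also $\partial_\ph W=O(1/|I^*|)$. Both quantities vanish if $V$ does not depend on $\ph$. This fixes $I_V$.

For fixed $I^*$, the functions $M^+$ and $W$ depend continuously on $H_1$, with a finite loss of derivatives and uniformly in $n$. This fixes $\mathcal U$. The negligible terms tend to zero as $n\to\infty$.
\end{proof}

\subsection{Invariant tori and their measure}

\begin{proof}[Proof of Theorem \ref{t:false}]
\emph{Step 1: tori.} We have no uniform twist, so we use the standard device of treating the parameters as actions. The map $\mathcal T_\alpha$ has a generating function $Y'\cdot\theta+\alpha\cdot Y'+F(Y',\theta,\alpha)$, with $F$ periodic in $\theta$ and small. The function
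\[
Y'\cdot\theta+\alpha'\cdot\psi+\alpha'\cdot Y'+F(Y',\theta,\alpha'),\qquad\psi\in\T^2,
\]
generates a map with actions $(Y,\alpha)$ and angles $(\theta,\psi)$. It preserves $\alpha$ and acts as $\mathcal T_\alpha$ on $(Y,\theta)$.

Its integrable part $\alpha\cdot Y$ is nondegenerate, with frequency vector $(\alpha,Y)$. So Theorem \ref{t:KAM} applies on a fixed box, with exponent $6$ and the constant $\gamma$ of Step 2. This determines $r$ and $\delta_0$ in Lemma \ref{l:close}. We take $\delta_0$ so small that the conjugacy $\Psi$ has Jacobian at least $\frac12$.

\emph{Step 2: frequencies in a thin window.} For fixed $n$, let $\underline\eps$ be the least value of $\eps$ as $\lambda$ varies. Then $\eps\le C\underline\eps$. Put $l=N\underline\eps/4$. We use tori whose $\theta_2$-frequency is $2\pi(\varpi-\lfloor NI^*\rfloor)$, with $\varpi$ in the window
\[
|\varpi-NI^*|\le l .
\]
Let $\gamma'\le1/20$. If $20k^3l\le1$, then by \eqref{dio} the inequality $\|k\varpi\|\ge\gamma'k^{-6}$ holds on the whole window. For any other $k\ge1$ it fails on a set of length at most
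\[
(2kl+2)\cdot2\gamma'k^{-7}\le Cl\gamma'k^{-4}.
\]
So for a small absolute $\gamma'$, half of the window satisfies all these inequalities.

For each such $\varpi$ and for $\gamma\le\gamma'$, the Diophantine condition in $\R^4$ excludes a set of measure $O(\gamma)$ in the other three frequencies. Fix $\gamma$ so that this is less than half of their box. The union $\mathcal K$ of the corresponding tori then has volume at least $c_1N\underline\eps$. Here and below the $c_i>0$ do not depend on $n$.

\emph{Step 3: location of the tori.} A point of $\mathcal K$ gives parameters $(\eps,I_0)$ and an orbit of \eqref{H} with $|I-I_0|\le C\eps$ for all time. On this orbit $k$ double returns take time $2\pi Nk+O(1)$. So $\varpi/N$ is the time average of $\dot\ph=I+\eps\partial_IH_1$.

Each return lasts a time of order $L$. Only a bounded part of it is spent away from the saddle, and the integral of $|x|+|y|$ over the rest is bounded. By \eqref{act} and Lemma \ref{l:close}, $|\varpi/N-I_0|\le\eps/4$. Consequently
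\begin{equation}\label{loc}
|I_0-I^*|\le\eps/2\qquad\text{on }\mathcal K .
\end{equation}
Thus $\alpha_2$ is confined on $\mathcal K$ to an interval of length $CN\underline\eps$. By Fubini's theorem, some slice of $\mathcal K$ with fixed $(\alpha,\psi)$ has $(Y,\theta)$-volume at least $c_2$. Let $\eps_n=\eps$ be the value that corresponds to this $\alpha$. The slice is a subset of the section whose flux measure $dI\,d\ph\,dH_\eps\,dt$ is at least $c_2\kappa^4\eps^2$.

\emph{Step 4: volume.} Follow each point of the slice backwards through the preceding passage near the saddle. There $xy=\eps(J+o(1))$, with $J$ close to $J_1$. So $0<xy\le\nu^2\eps/4$ if $\kappa$ is small.

The orbit spends time $\log2+o(1)$ in the region $\frac12\le x/y\le2$. During this time
\[
p^2+q^2=(1+o(1))(x^2+y^2)\le(\tfrac52+o(1))\,xy<\nu^2\eps .
\]
Also $|I-I^*|<\eps$, by \eqref{act} and \eqref{loc}. These orbit segments are disjoint, so they fill a volume of at least $c_3\eps^2$ in $D^\nu_\eps(I^*)$. The whole of $D^\nu_\eps(I^*)$ has volume $8\pi^3\nu^2\eps^2$. This proves the theorem.
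\end{proof}

\appendix
\section{A limit theorem and a KAM theorem}\label{app}

The first statement is a special case of \cite[Chapter 7, Theorem 4.1]{EK}.

\begin{thm}\label{t:EK}
Let $b$ and $\sigma>0$ be smooth and constant near $\pm\infty$. For each $\eps$ let $(X_k)$ be a real process adapted to a filtration $(\mathcal F_k)$, with $|X_{k+1}-X_k|\le C\eps$ and $X_0\to I^*$. Suppose that for every $S$ the sums
\begin{gather*}
\sum_{k<n}\big(\E[X_{k+1}-X_k\mid\mathcal F_k]-\eps^2b(X_k)\big),\\
\sum_{k<n}\big(\operatorname{Var}[X_{k+1}-X_k\mid\mathcal F_k]-\eps^2\sigma^2(X_k)\big)
\end{gather*}
tend to zero in probability, uniformly in $n\le S\eps^{-2}$. Then $s\mapsto X_{\lfloor s\eps^{-2}\rfloor}$ converges in law to the solution of \eqref{SDE}.
\end{thm}

The second is P\"oschel's theorem \cite{Po}, in its version for maps \cite{Sh}.

\begin{thm}\label{t:KAM}
Let $h$ be a nondegenerate quadratic form on $\R^d$, let $B'\Subset B$ be bounded open boxes, and let $\gamma>0$ and $\tau>d+1$. There is $r$ with the following property. If $F$ is small enough in $C^r(B\times\T^d)$, then for the symplectic map $\mathcal T$ generated by $P'\cdot\Theta+h(P')+F(P',\Theta)$ there is a $C^1$ embedding $\Psi:B'\times\T^d\to B\times\T^d$ such that
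\[
\mathcal T\circ\Psi(P,\Theta)=\Psi(P,\Theta+\nabla h(P))
\]
whenever $\operatorname{dist}(k\cdot\nabla h(P),2\pi\Z)\ge\gamma|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$. As $\|F\|_{C^r}\to0$, the embedding $\Psi$ tends to the identity in $C^1$.
\end{thm}

\end{document}
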